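\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mathcal O}
\newcommand{\Shext}{\mathcal Ext}
\newcommand{\Shend}{\mathcal End}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Hyperk\"ahler manifolds as moduli spaces]{Hyperk\"ahler manifolds as moduli spaces of vector bundles on themselves}
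\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\ge5$, of arbitrary deformation type and Picard number. We prove that $X$ is a fine moduli space of slope-stable vector bundles on $X$ itself, and that the universal bundle is the kernel of an autoequivalence of $D^b(X)$. The existence of an autoequivalence with kernel of non-zero rank was recorded as an open question by Maulik, Shen and Yin already for manifolds of $K3^{[n]}$-type. The bundle is built from two Lagrangian fibrations on a deformation of $X$. Their singular fibers are unknown, and we control the semistable sheaves they carry by quantizing the manifold in positive characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Beauville--Mukai system is a family of compactified Jacobians, and it is also a moduli space of sheaves on a K3 surface. Most of what we know about it comes from the second description. Arbarello, Sacc\`a and Ferretti \cite{ASF} asked how much of this survives when the Jacobians are replaced by other abelian varieties. They studied Prym varieties of curves on an Enriques surface, and recovered a modular description by taking a fixed locus in a moduli space on the covering K3. They also met the basic difficulty of the subject: over reducible curves one finds strictly semistable sheaves, and these produce singularities.

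The SYZ theorem \cite{EM,OA} has made their question a general one. Every hyperk\"ahler manifold with $b_2\ge5$ deforms to a Lagrangian fibration, and its fibers are not assumed to be Jacobians or Prym varieties. Is such a manifold a moduli space of sheaves? One cannot ask for sheaves on a K3 or abelian surface, since already the polarized manifolds of $K3^{[n]}$-type have too many moduli. We show that the answer is always yes if the manifold itself takes the place of the surface.

The model is Mukai's theory for abelian varieties and K3 surfaces \cite{Mu78,Mu81,Mu87}. In higher dimension, Markman \cite{Ma24} constructed Fourier--Mukai kernels on products of manifolds of $K3^{[n]}$-type which are stable twisted bundles, and deformed them along twistor lines. This method was developed in \cite{KK,MSYZ}. Kernels of this kind for generalized Kummer varieties are due to Donovan, Wang and Zhang (see \cite{WW}), and Hartlieb and Shah \cite{HS} obtain twisted hyperholomorphic kernels from transverse Lagrangian fibrations. Hyperk\"ahler moduli spaces of bundles on fourfolds were found by Bottini \cite{Bo} and O'Grady (see \cite{OG}). Maulik, Shen and Yin \cite{MSY} record as open the question whether every variety of $K3^{[n]}$-type has an autoequivalence with kernel of non-zero rank.

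In the known deformation types one has a surface, or a family of curves, to work with. For compactified Jacobians, for instance, Arinkin's duality theorem \cite{Ar} rests on the geometry of Hilbert schemes of points. We have no such model, and we must understand the limits of vector bundles on abelian varieties as these degenerate to a fiber about which nothing is known. Theorem \ref{fibers} says that, when the Picard number is maximal, these limits are Cohen--Macaulay, and that each of them has non-zero Ext groups with only finitely many stable sheaves of the same kind.

We prove this by reduction modulo $p$. For infinitely many $p$ the symplectic form becomes locally exact, and we write down a family of algebras which joins the Frobenius twist of the manifold to the manifold itself. It is an elementary version of the Frobenius-constant quantizations of Bezrukavnikov and Kaledin \cite{BK}, in the global form due to Bogdanova, Vologodsky, Kubrak and Mundinger \cite{BV,BKM}. The use of such quantizations to produce derived equivalences goes back to Kaledin \cite{Ka}. Our observation is that specialization along this family preserves a bounded class of semistable sheaves, while multiplying the degree of any positive-dimensional family of them on a fixed fiber by at least $p$. This forces finiteness.

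From there we argue in characteristic zero. The homological method of Bridgeland and Maciocia \cite{BM}, together with a dimension count in cohomology, shows that for a suitable Hilbert polynomial no strictly semistable limit occurs. Each Lagrangian fibration satisfying a mild condition on its divisors then gives an autoequivalence. Two fibrations give a stable vector bundle, which we carry to $X$ along twistor lines.

Here is the result. We write $\Lambda_h$ for the dual Lefschetz operator of an ample class $h$.

\begin{theorem}\label{main}
Let $X$ be a projective hyperk\"ahler manifold with $b_2(X)\ge5$, and let $h$ be an ample class. There is a vector bundle $\mc E$ on $X\times X$ with the following properties.

i) It is the kernel of an autoequivalence $\Phi_{\mc E}$ of $D^b(X)$.

ii) The bundles $E_x=\mc E|_{\{x\}\times X}$ are all slope-stable for a polarization which may be taken arbitrarily close to the ray of $h$. The map $x\mapsto[E_x]$ is an isomorphism of $X$ onto a connected component of the moduli space of semistable sheaves on $X$.

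iii) On the subring of $H^*(X,\Q)$ generated by $H^2(X,\Q)$, the functor $\Phi_{\mc E}$ acts as
\[
e^{h/r}\circ\exp(c\Lambda_h)\circ e^{-h/r}
\]
for some integer $r>0$ and some rational $c\ne0$.
\end{theorem}

\begin{cor}\label{free}
Every projective hyperk\"ahler manifold with $b_2\ge5$ has an autoequivalence with kernel of non-zero rank, and its group of autoequivalences contains a free group of rank two.
\end{cor}

All known hyperk\"ahler manifolds have $b_2\ge7$. For the unknown ones, the proof depends on the recent SYZ theorem, stated as (F2) below.

\section{Notation}\label{notation}

A hyperk\"ahler manifold $X$ is a simply connected compact K\"ahler manifold, of dimension $2n$, with $H^{2,0}(X)$ spanned by a symplectic form $\sigma$. We denote by $q$ the Beauville--Bogomolov form and set $v(F)=\ch(F)\sqrt{\td_X}$. For a family $\mc F$ of sheaves on $X$ we also write $v(\mc F)=\ch(\mc F)\sqrt{\td_X}$. The Picard number is \emph{maximal} if it equals $b_2-2$.

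We use the following consequences of the Fujiki relation. If $\omega$ is K\"ahler, then $\int x\,\omega^{2n-1}$ is a positive multiple of $q(x,\omega)$, the factor depending only on $q(\omega)$. If $\ell\neq0$ is isotropic, then $\int x_1\cdots x_n\ell^n$ is a fixed positive multiple of $\prod q(x_i,\ell)$. We also need five general facts.

\smallskip
(F1) \cite{AV15,AV20}. If $b_2\ge5$, there is a constant $C$, depending only on the deformation class, with the following property. Call an integral class $\delta$ \emph{short} if $-C\le q(\delta)<0$. A segment in the positive cone which starts at a K\"ahler class, and meets no $\delta^\perp$ with $\delta\in\NS(X)$ short, consists of K\"ahler classes.

\smallskip
(F2) \cite[Theorem 1.2]{EM}, \cite{OA}. If $\ell\in\NS(X)_\Q$ is non-zero, nef and isotropic, there is a Lagrangian fibration $f:X\to B$ such that $\ell$ is the pull-back of an ample $\Q$-divisor. All fibers of $f$ have dimension $n$ \cite{Mat}, and the general one is an abelian variety.

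\smallskip
(F3) \cite{LL,Ve1,Ta}. Let $\widetilde H=\Q\alpha\oplus H^2(X,\Q)\oplus\Q\beta$ be the sum of $H^2$ and a hyperbolic plane, with $\alpha$ and $\beta$ isotropic. The Lie algebra $\mathfrak g=\mathfrak{so}(\widetilde H)=\bigwedge^2\widetilde H$ acts faithfully on $H^*(X,\Q)$. Here $\beta\wedge x$ acts as cup product with $x$, and $\alpha\wedge h$ as a non-zero multiple of $\Lambda_h$. The subalgebra $\mathfrak{so}(H^2)$ acts by derivations and kills the Chern classes of $X$. Over $\R$ it contains the $\mathfrak{su}(2)$ of every hyperk\"ahler metric.

The line spanned by the class of a point has the same stabilizer in $\mathfrak g$ as $\Q\beta$. For $\ell\in H^2$ non-zero and isotropic, the line $\Q\ell^n$ has the same stabilizer as $\Q\ell$. The nilradicals of these stabilizers are $\beta\wedge H^2$ and $\ell\wedge\ell^\perp$. By Taelman's theorem, the action on cohomology of any autoequivalence of $D^b(X)$ normalizes $\mathfrak g$.

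\smallskip
(F4) \cite{Ve1,Ma11}. Two marked manifolds in the same component of the moduli space are joined by a chain of twistor lines whose nodes have trivial Picard group. A parallel transport Hodge isometry which sends a K\"ahler class to a K\"ahler class is induced by an isomorphism.

\smallskip
(F5) (Bondal--Orlov, Bridgeland \cite{Br}). Let $X$ be projective. A sheaf $\mc F$ on $X\times X$, flat over the first factor, is the kernel of an equivalence if and only if every $F_x$ is simple and $\Ext^*(F_x,F_y)=0$ for $x\ne y$. In this case the Kodaira--Spencer maps $T_xX\to\Ext^1(F_x,F_x)$ are bijective.

\smallskip
The facts we need about manifolds of maximal Picard number are proved in the Appendix.

\section{Sheaves on the fibers of a Lagrangian fibration}\label{sheaves}

In Sections \ref{sheaves}--\ref{fm}, $X$ is a projective hyperk\"ahler manifold of maximal Picard number, $h$ is an ample line bundle, and $f:X\to B$ is a Lagrangian fibration with isotropic class $\ell$. We let $\pi:X\to\PP^n$ be the composition of $f$ with a finite morphism $B\to\PP^n$, and we fix an integer $r>0$.

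\subsection{The classes $\mc S_a$}

We define stability for pure sheaves of dimension $n$ as Gieseker and Simpson do, but with the polynomial
\[
P_F(t)=\int_X v(F)\,e^{th}
\]
in place of the Hilbert polynomial.

\begin{defin}
For $a\in\Z$, let $\mc S_a$ be the class of semistable sheaves $F$, supported on finitely many fibers of $\pi$, such that
\[
P_F(t)=\rho\,(rt+a)^n\qquad\text{for some }\ 0<\rho=\rho(F)\le1 .
\]
\end{defin}

The condition on the support says that $\ell h^{n-1}\ch_n(F)=0$, so it is open and closed in families. Since $\rho\, r^nn!$ is an integer, $\rho$ takes finitely many values. Tensoring by $h$ identifies $\mc S_a$ with $\mc S_{a+r}$. The Jordan--H\"older factors of a member of $\mc S_a$ belong to $\mc S_a$.

The following theorem is proved in Section \ref{modp}.

\begin{theorem}\label{fibers}
a) Every sheaf in $\mc S_a$ is Cohen--Macaulay.

b) Given $G\in\mc S_a$, there are only finitely many stable $F\in\mc S_a$ with $\Ext^*(F,G)\ne0$.
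\end{theorem}

\subsection{Moduli spaces}

Let $\mc B$ be a coherent sheaf of algebras on a polarized projective scheme, over a base of finite type over $\Z$ or over a field. By Simpson \cite[Theorem 4.7]{Si} and Langer \cite[Theorem 1.1]{La}, the semistable $\mc B$-modules on the fibers with Hilbert polynomial $P$ form a bounded family. They have a moduli scheme, constructed by geometric invariant theory, with the following properties.

\smallskip
(M1) Its geometric points are S-equivalence classes. The stable locus commutes with base change, and the stack of stable modules is a $\mathbb G_m$-gerbe over it.

(M2) A semistable module over the fraction field of a discrete valuation ring extends to a flat family with semistable special fiber. This is Langton's theorem, whose proof by elementary modifications applies to modules (\cite[Theorem 2.B.1]{HL}, \cite[Section 5]{La}). In particular the moduli scheme is projective over the base.

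(M3) Let $\lambda_m$ be the determinant of the direct image of the $m$-th twist of a family. For $m'\gg m\gg0$, the class $P(m)\lambda_{m'}-P(m')\lambda_m$ comes from a relatively ample $\Q$-divisor on the moduli scheme.

\smallskip
The next lemma reduces our notion of stability to this one.

\begin{lem}\label{twist}
Let $Z$ be a smooth projective variety over an algebraically closed field, and let $c\in CH^*(Z)_\Q$ have constant term $1$. Then $c=\ch(V)/\rk V$ for some vector bundle $V$.
\end{lem}

\begin{proof}
The set of classes $\ch(V)/\rk V$ is closed under products and rational convex combinations. Every element of $K_0(Z)$ becomes the class of a vector bundle after adding a trivial bundle. Hence, for $y$ without constant term, the set contains $1+\eps y$ for all small rational $\eps$. By convexity it contains $c^{1/k}=1+\sum_{j\ge1}(\log c)^j/(k^jj!)$ for $k\gg0$, and so it contains $c$.
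\end{proof}

Take $c=\td_X^{-1/2}$. The Hilbert polynomial of $V\otimes F$ is then $\rk V\cdot P_F$, so $F$ is (semi)stable if and only if the $\Shend(V)$-module $V\otimes F$ is. We denote by $M_{a,\rho}$ the resulting moduli scheme of the sheaves in $\mc S_a$ with a given $\rho$.

\begin{lem}\label{link}
Let $N$ be a flat family of modules over a complete discrete valuation ring with algebraically closed residue field. Suppose that the generic fiber is stable and the special fiber $N_0$ is semistable. Join two Jordan--H\"older factors of $N_0$ by an edge if some Ext group between them, in either direction, is non-zero. Then the resulting graph is connected.
\end{lem}

\begin{proof}
Otherwise $N_0=N_1\oplus N_2$ with $N_i\neq0$ and $\Ext^1(N_1,N_2)=0$. The submodule $N_1$ then lifts to a flat submodule of $N$ with the same reduced Hilbert polynomial, contradicting the stability of the generic fiber.
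\end{proof}

\subsection{Determinant classes and jump loci}\label{det}

Let $\mc F$ be a family of sheaves in $\mc S_a$ over a smooth projective curve $\Gamma$. By Riemann--Roch, the degree on $\Gamma$ of the class in (M3) is a constant multiple of $\int_{X\times\Gamma}v(\mc F)\,w$, where $w=P(m)e^{m'h}-P(m')e^{mh}$. As $m$ and $m'$ vary, these $w$ span the space of polynomials in $h$ with $\int_Xv(F)w=0$. Since $P_F$ is a multiple of $(t+a/r)^n$, this space is also spanned by the classes $e^{-ah/r}h^{n-j}$ with $j\ne0$. So there are $\Q$-divisor classes $\delta_1,\dots,\delta_n$ on $M_{a,\rho}$ with
\begin{equation}\label{delta}
\deg_\Gamma\delta_j=\int_{X\times\Gamma}v(\mc F)\,e^{-ah/r}h^{n-j}.
\end{equation}
The integrals with $j<0$ vanish when all the sheaves are supported on one fixed fiber. Hence a fixed combination $\sum_{j\geq1} c_j\delta_j$ agrees with an ample class $\Theta$ on all such families.

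Let $W$ be an irreducible $d$-dimensional subvariety of the stable locus, and let $\delta^I$ be a monomial of degree $d$ in the $\delta_j$. We write $\delta^I\cdot W$ for the intersection number on the closure of $W$. \emph{These numbers are determined by the degrees \eqref{delta} on the complete curves whose generic point lies in $W$.} Indeed, on any projective compactification of $W$, a divisor of degree zero on general complete intersection curves has zero intersection with every product of $d-1$ divisors. Each such curve carries a family after a finite base change, by (M1) and (M2).

Finally, fix $i$ and $G\in\mc S_a$. The locus
\[
J^i(G)=\{F\in M_{a,\rho}^{\rm st}\ :\ \Ext^i(F,G)\ne0\}
\]
has a natural scheme structure. Locally, represent $\RHom(F,G)$ near degree $i$ by a complex $(C^\bullet,d)$ of vector bundles, and take the minors of $d^{i-1}\oplus d^i$ of size $\rk C^i$. This ideal does not depend on the choices and commutes with base change \cite[Section 2]{BW}. The same construction applies to flat families of modules.

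\section{Reduction modulo $p$}\label{modp}

Spread out $X$, $\sigma$, $h$, $\pi$, the bundle $V$ and the moduli schemes over a subring $R\subset\C$ which is smooth and of finite type over $\Z$. We shrink $\operatorname{Spec}R$ freely. The classes $\mc S_a$ are defined on every geometric fiber, and for $0\le a<r$ they form a bounded family over $R$.

By \cite{Ko}, the sheaf $R^2\pi_*\OO_X$ is torsion free and $H^2(X,\OO_X)\to H^0(R^2\pi_*\OO_X)$ is onto. Since $\bar\sigma$ vanishes on the smooth fibers, $H^0(R^2\pi_*\OO_X)=0$. We may assume that torsion freeness and this vanishing hold on all geometric fibers over $R$, and that there the geometric generic fiber of $\pi$ is a disjoint union of abelian varieties.

By Proposition \ref{exact}, there are closed points of $\operatorname{Spec}R$, of arbitrarily large characteristic $p$, at which
\begin{equation}\label{eta}
\sigma=d\eta\qquad\text{for some }\ \eta\in H^0(\Omega^1/d\OO).
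\end{equation}
Fix such a point with $p$ odd, and let $k$ be an algebraic closure of its residue field. Let $Z$ be the fiber over $k$ and let $\Fr:Z\to Z'$ be the relative Frobenius. Then $Z'$ is also a geometric fiber over $R$, and $\Fr^*h=ph$.

\subsection{A family of algebras}

Let $\mc D$ be the sheaf of $k[\eps]$-algebras generated by $\OO_Z$ and by symbols $y_\xi$, left $\OO_Z$-linear in the vector field $\xi$, with relations
\[
[y_\xi,g]=\eps\,\xi(g),\qquad [y_\xi,y_\zeta]=\eps\,y_{[\xi,\zeta]}+\sigma(\xi,\zeta).
\]
Since $\sigma$ is closed, this is a twisted enveloping algebra of a Lie algebroid, and its associated graded algebra is $\operatorname{Sym}T_Z[\eps]$. Represent $\eta$ locally by a $1$-form. Then $y_\xi\mapsto\eps\xi+\eps^{-1}\eta(\xi)$ identifies $\mc D[\eps^{-1}]$ with $D_Z[\eps^{\pm1}]$, where $D_Z$ is the sheaf of crystalline differential operators. Write $\xi^{[p]}$ for the $p$-th power of $\xi$ as a derivation, and set
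\[
c(\xi)=y_\xi^p-\eps^{p-1}y_{\xi^{[p]}}-\eps^{p-2}\bigl(\xi^{p-1}(\eta(\xi))-\eta(\xi^{[p]})\bigr).
\]
The last term vanishes when $\eta$ is exact, so $c(\xi)$ does not depend on the local representative. Jacobson's formula $(\xi+g)^p=\xi^p+g^p+\xi^{p-1}(g)$ gives
\begin{equation}\label{central}
c(\xi)=\eps^p(\xi^p-\xi^{[p]})+\eps^{-p}\eta(\xi)^p .
\end{equation}
Thus $c(\xi)$ is central, and $p$-linear in $\xi$. We define
\[
\mc A=\mc D/(c(\xi)).
\]
In \'etale coordinates, $c(\partial_i)$ is $y_{\partial_i}^p$ plus a function. So the monomials in the $y_{\partial_i}$ with exponents less than $p$ form a basis of $\mc A$ over $\OO_Z[\eps]$. We regard $\mc A$ as a locally free algebra of rank $p^{4n}$ on $Z'\times\mathbb A^1_\eps$.

For a module $N$ over a fiber of $\mc A$, or a family of such modules, let $\ch(N)$ be its Chern character as a sheaf on $Z'$, and put
\[
v(N)=\frac{\ch(N)}{\ch(\Fr_*\OO_Z)}\sqrt{\td_{Z'}},\qquad P_N(t)=\int_{Z'}v(N)e^{th}.
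\]
Stability of $\mc A$-modules refers to $P_N$. By Lemma \ref{twist}, properties (M1)--(M3) hold for it.

\begin{lem}\label{zero}
There is a vector bundle $S$ of rank $p^n$ on $Z$ with $\mc A/\eps\mc A=\Fr_*\Shend(S)$. The modules over $\mc A/\eps\mc A$ are therefore the sheaves $\Fr_*(S\otimes F)$, with $F$ a sheaf on $Z$. For sheaves and for families of sheaves,
\begin{equation}\label{scale}
v(\Fr_*(S\otimes F))=p^{-n}\Fr_*v(F).
\end{equation}
\end{lem}

\begin{proof}
At $\eps=0$ the functions are central, and the relations become $[y_\xi,y_\zeta]=\sigma(\xi,\zeta)$ and $y_\xi^p=0$. So we have the bundle of algebras associated with the symplectic frame bundle of $T_Z$ and the reduced Weyl algebra $\operatorname{End}_k\bigl(k[x_1,\dots,x_n]/(x_i^p)\bigr)$. The action of $Sp_{2n}$ on this matrix algebra comes from a linear representation, because $Sp_{2n}$ is simply connected. Let $S$ be the associated bundle.

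Characters of $Sp_{2n}$ are self-dual, so $\ch(S)=\ch(S^\vee)$. Both $\Shend(S)$ and $\Fr^*\Fr_*\OO_Z$ have filtrations whose associated graded is the symmetric algebra of $T_Z\cong\Omega^1_Z$ modulo $p$-th powers. If $x$ runs over the Chern roots of $T_Z$, we get
\[
\ch(S)^2=\Fr^*\ch(\Fr_*\OO_Z)=\prod_x\frac{1-e^{-px}}{1-e^{-x}}=p^{2n}\frac{\td_Z}{\Fr^*\td_{Z'}} .
\]
By Riemann--Roch and the projection formula, the left side of \eqref{scale} is
\[
\Fr_*\left(\frac{\ch(S)\ch(F)\td_Z}{\ch(S)^2\,\Fr^*\sqrt{\td_{Z'}}}\right)=p^{-n}\Fr_*\bigl(\ch(F)\sqrt{\td_Z}\bigr).\qedhere
\]
\end{proof}

Let $K$ be an algebraic closure of $k((s))$, where $s=\eps^{-1}$.

\begin{lem}\label{generic}
Let $b\in\PP^n(k)$. On the formal completion of $Z'_K$ along $\pi^{-1}(b)$ we have $\mc A_K\cong\Shend(E)$, for a vector bundle $E$ of rank $p^{2n}$. The functor $F\mapsto E\otimes F$ is an equivalence between sheaves and $\mc A_K$-modules supported on this fiber. It preserves Ext groups, the polynomial $P$, stability, and the integrals \eqref{delta}.
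\end{lem}

\begin{proof}
The $k[s]$-subalgebra $\mc A^\infty\subset\mc A[\eps^{-1}]$ generated by $\OO_Z$ and the elements $sy_\xi$ is, by \eqref{central}, locally equal to
\[
D_Z[s]/\bigl(\xi^p-\xi^{[p]}+s^{2p}\eta(\xi)^p\bigr).
\]
Since $D_Z$ is an Azumaya algebra over $T^*Z'$ \cite[Theorem 2.2.3]{BMR}, $\mc A^\infty$ is an Azumaya algebra on $Z'\times\mathbb A^1_s$. At $s=0$ it is $\Shend(\Fr_*\OO_Z)$.

We lift the splitting module $\Fr_*\OO_Z$ order by order in $s$, over each $\pi^{-1}(U)$ with $U\subset\PP^n$ affine. Suppose that lifts modulo $s^j$ have been chosen. The obstructions to continuing are sections $o_U$ of $R^2\pi_*\OO$ over $U$. On an overlap two lifts differ by a line bundle, and the difference of the $o_U$ is the obstruction to lifting this line bundle. It vanishes at the generic point of $\PP^n$, because the Picard scheme of an abelian variety is smooth. As $R^2\pi_*\OO$ is torsion free, the $o_U$ glue to a global section, which must be zero. So all the lifts continue.

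Restrict them to the infinitesimal neighborhoods of $\pi^{-1}(b)$. Grothendieck's existence theorem gives compatible splitting modules over $k[[s]]$, and we let $E$ be their base change to $K$. Morita theory gives the equivalence. It preserves Ext groups, since for modules supported on the fiber these depend only on the formal completion. On the fiber, $E$ is a deformation of $\Fr_*\OO_Z$, hence algebraically equivalent to it. This gives the numerical statements, and with them the statement on stability.
\end{proof}

We now combine the two lemmas. Let $G\in\mc S_a$ be a sheaf on $Z'$ supported on $\pi^{-1}(b)$. The module $E\otimes G$ is defined over a finitely generated extension $K_1\subset K$ of $k(\eps)$, which we are free to enlarge. Choose a discrete valuation ring $O$ with fraction field $K_1$ which dominates $k[\eps]_{(\eps)}$. By (M2), $E\otimes G$ extends to a flat family $\mc G$ over $O$ with semistable special fiber $\Fr_*(S\otimes G_0)$. The sheaf $G_0$ is supported on a fiber, and \eqref{scale} gives
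\[
P_{G_0}(t)=p^nP_G(t/p)=\rho(G)\,(rt+pa)^n .
\]
So $G_0\in\mc S_{pa}$. Up to a twist by $h$, it lies in a bounded family which does not depend on $p$.

\subsection{Proof of Theorem \ref{fibers} a)}

Suppose that $\Shext^i(G,\OO)\ne0$ for some $i>n$, some $a$ and some $G\in\mc S_a$. Fix this $i$, and let $e$ be the largest dimension of these sheaves as $a$ and $G$ vary. Then $e\le2n-i<n$. By boundedness and constructibility we may assume the following on every geometric fiber over $R$: these sheaves have dimension at most $e$, equality occurs, and their multiplicities in dimension $e$ are at most a constant $C_1$.

Choose $G$ on $Z'$ for which equality occurs. Passing to a summand, we may assume that it lies on one fiber. Put $\mc H=\Shext^i_{\mc A}(\mc G,\mc A_O)$. Its generic fiber is $\Shext^i(G,\OO)\otimes E^\vee$, of multiplicity at least $p^{2n}$. Its special fiber embeds in $\Fr_*(\Shext^i(G_0,\OO)\otimes S^\vee)$, by the exact sequence of multiplication by a uniformizer. The latter sheaf has dimension at most $e$, and multiplicity at most $C_1p^{n+e}$ in dimension $e$, because $\Fr^*h=ph$. Semicontinuity gives $p^{2n}\le C_1p^{n+e}$, which is false for large $p$. \qed

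\subsection{Proof of Theorem \ref{fibers} b)}

We use induction on $\rho=\rho(F)$, treating all $a$ and $G$ at once. Fix $i$, and let $d$ be the largest dimension of the schemes $J^i(G)\subset M^{\rm st}_{a,\rho}$. Suppose that $d\ge1$. By boundedness and constructibility we may assume the following on every geometric fiber over $R$.

\begin{enumerate}
\item The statement holds for stable sheaves $F$ with $\rho(F)<\rho$.
\item We have $\dim J^i(G)\le d$ for all $G$, with equality for some $G$.
\item For all $G$ and all monomials $\delta^I$ of degree $d$ we have $\sum_Y m_Y|\delta^I\cdot Y|\le C_2$. Here $Y$ runs over the $d$-dimensional components of $J^i(G)$, $m_Y$ is the multiplicity of $Y$, and $C_2$ is a constant.
\end{enumerate}

Choose $G$ on $Z'$ and a reduced irreducible component $W\subset J^i(G)$ of dimension $d$. A stable sheaf has connected support, and the sheaves in $W$ meet the support of $G$. So they all lie on one fiber $\pi^{-1}(b)$, and we may assume that $G$ does too. A fixed multiple of $\Theta$ is an ample Cartier divisor over $R$, and $\Theta=\sum c_j\delta_j$ numerically on $W$. Hence some monomial satisfies
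\begin{equation}\label{lower}
|\delta^I\cdot W|\ge c_0,
\end{equation}
with $c_0>0$ independent of $p$.

Let $\mc N\to\mathbb A^1_\eps$ be the moduli scheme of semistable $\mc A$-modules with polynomial $\rho(rt+a)^n$. As in Section \ref{det}, it carries classes $\delta_j$ satisfying \eqref{delta}. Lemma \ref{generic} gives a monomorphism $W_K\to\mc N_K^{\rm st}$. We may assume that the closure of its image is defined over $K_1$. Let $\mc W$ be the closure of this variety in $\mc N_O$. It is integral, and flat and projective over $O$. Let $\mc W_0$ be its geometric special fiber. By Lemma \ref{generic} and the remark in italics in Section \ref{det},
\begin{equation}\label{flat}
\delta^I\cdot W=\delta^I\cdot\mc W_0 .
\end{equation}

The stable part of $\mc W$ is reduced, and $\Ext^i_{\mc A}(-,\mc G)$ is non-zero at its generic point. It is therefore a closed subscheme of the corresponding jump scheme. By Lemma \ref{zero} and base change,
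\begin{equation}\label{inside}
\mc W_0^{\rm st}\subset J^i(G_0)\subset M^{\rm st}_{pa,\rho}\qquad\text{as schemes.}
\end{equation}

We claim that $\mc W_0$ has only finitely many strictly semistable points. By (M2), such a point is represented by a module $\Fr_*(S\otimes F_0)$ which is a flat limit of stable modules belonging to $\mc W$. By semicontinuity $\Ext^i(F_0,G_0)\neq0$, so some Jordan--H\"older factor of $F_0$ has a non-zero Ext group with $G_0$. By Lemma \ref{link}, each of the other factors is joined to this one by a chain of non-zero Ext groups, whose direction is irrelevant by Serre duality. The factors are bounded in number and have smaller $\rho$. Applying (1) repeatedly, we find finitely many possibilities for them. This proves the claim.

Since $d\ge1$, every component of $\mc W_0$ meets the stable locus. By (2) and \eqref{inside}, it is the closure of a component $Y$ of $J^i(G_0)$, and it has multiplicity at most $m_Y$. Now compare the classes $\delta_j$ on $\mc N$ and on $M_{pa,\rho}$. For a family $\mc F$ of sheaves on $Z$, formula \eqref{scale} gives
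\[
\int v(\Fr_*(S\otimes\mc F))\,e^{-ah/r}h^{n-j}=p^{-j}\int v(\mc F)\,e^{-pah/r}h^{n-j}.
\]
All the indices $j$ are at least $1$. So (3) yields $|\delta^I\cdot\mc W_0|\le C_2\,p^{-d}$. For large $p$ this contradicts \eqref{lower} and \eqref{flat}. \qed

\section{The Fourier--Mukai transform along the fibers}\label{fm}

We return to characteristic zero. Let $A$ be a general fiber of $f$.

\begin{theorem}\label{fmthm}
Suppose that every $D\in\NS(X)$ with $q(D,\ell)>0$ is $f$-ample, and that $2\chi(A,h)$ divides $r$. Then there is an autoequivalence of $D^b(X)$ whose kernel $\mc K$ is a sheaf on $X\times_BX$, flat over the first factor. The sheaves $K_x$ are Cohen--Macaulay of dimension $n$, and $v(K_x)$ is a non-zero multiple of $e^{h/r}\ell^n$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{The smooth fibers}

Over a dense open set $U\subset B$, the family $X_U$ is a torsor under an abelian scheme $J$, and $h$ defines a polarization $\lambda:J\to\widehat J$. Its kernel is killed by $\chi(A,h)$. So there is a polarization $\mu:\widehat J\to J$ with $\mu\lambda=r/2$. Let $L$ be the pull-back of the Poincar\'e bundle by $(1,\mu)$. The Fourier transform of $L^{-1}$ is a vector bundle on $J$, whose Chern character on the fibers is $r^ne^{h/r}/\chi(A,h)$ \cite{Mu81}. Pull it back by the difference map $X_U\times_UX_U\to J$.

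We obtain a family of bundles $F_x$, $x\in X_U$, with $F_x$ living on the fiber through $x$. \'Etale locally over $U$, the associated functor is conjugate by the Fourier transform to tensoring by $L^{-1}$. It is therefore an autoequivalence of $D^b(X_U)$. In particular $\Ext^*_X(F_x,F_y)=0$ for $x\ne y$.

The $F_x$ are simple and semihomogeneous, hence Gieseker stable \cite[Proposition 6.16]{Mu78}. The Chern classes of $X$ vanish on the smooth fibers. So the $F_x$ are stable in our sense, $v(F_x)$ is a non-zero multiple of $e^{h/r}\ell^n$, and
\[
P_{F_x}(t)=(rt+1)^n,\qquad\chi(F_x)=1 .
\]

Let $M$ be the normalization of the closure of the image of the injective map $X_U\to M_{1,1}$. It is birational to $X$.

There is a smooth projective variety $Y$ with a flat family $\mc F$ of semistable sheaves inducing a generically finite surjection $u:Y\to M$. To see this, take the closure of our family in the Quot scheme and resolve it equivariantly. Then apply Kirwan's blow-ups \cite{Ki}, using linearizations close to the pulled-back one so that semistable points map to semistable points \cite{Re}. Afterwards every semistable point is stable. The quotient by the special linear group is then a proper Deligne--Mumford stack carrying a family, and we let $Y$ be a generically finite cover of it.

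We may assume that $Y\dashrightarrow X$ is a morphism. Then $F_y$ is supported on the fiber of $f$ over the image of $y$. Since S-equivalent sheaves have the same support and $M$ is normal, $M\dashrightarrow B$ is a morphism. As $X_U$ is proper over $U$, we have $M_U=X_U$.

Every point of $M$ is a limit of stable sheaves. So Lemma \ref{link} and Theorem \ref{fibers} b) give:
\begin{equation}\label{finite}
\text{for every }G\in\mc S_1,\text{ the set }\ \{u(y):\Ext^*(F_y,G)\ne0\}\subset M\ \text{ is finite.}
\end{equation}
More precisely, only finitely many points of $M$ have a Jordan--H\"older factor with a non-zero Ext group with some factor of $G$.

\subsection{The moduli space is $X$}

\begin{lem}\label{orth}
Let $M^\circ\supset X_U$ be a smooth open subset of $M$ whose points are represented by a flat family of semistable sheaves. Then these sheaves are simple, there are no non-zero Ext groups between two distinct members, and $\omega_{M^\circ}$ is trivial.
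\end{lem}

\begin{proof}
Let $Q$ be the complex on $M^\circ\times M^\circ$ with fibers $\RHom(F_m,F_{m'})$. Locally it is a complex of vector bundles in degrees $0,\dots,2n$. Its support is quasi-finite over the second factor, so it has codimension at least $2n$. By the acyclicity lemma $Q=\mc Q[-2n]$, where $\mc Q$ is a Cohen--Macaulay sheaf of pure dimension $2n$.

Every component of the support of $\mc Q$ therefore dominates $M^\circ$. Over $U$ our family defines an equivalence, so there $\mc Q$ is a line bundle on the diagonal. Having no embedded points, $\mc Q$ is everywhere a sheaf on the diagonal. It is maximal Cohen--Macaulay of rank one there, hence a line bundle.

The derived restriction of $Q$ to the diagonal has the locally free cohomology sheaves $\mc Q\otimes\Omega^{2n-i}_{M^\circ}$, in degree $i$. These commute with base change, so the sheaves $F_m$ are simple. The sheaf in degree $0$ is trivialized by the identity, and the one in degree $2n$ by Serre duality. Hence $\mc Q\otimes\omega_{M^\circ}$ and $\mc Q$ are both trivial.
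\end{proof}

\begin{lem}\label{iso}
The birational map $M\dashrightarrow X$ is an isomorphism.
\end{lem}

\begin{proof}
By (M2), the family $F_x$ extends across the generic point of each divisor in $M\smallsetminus X_U$. So Lemma \ref{orth} applies to an open set $M^\circ$ whose complement has codimension at least two. The form $\sigma^n$ pulls back to a regular section of the trivial bundle $\omega_{M^\circ}$, which must vanish nowhere. Therefore $M\dashrightarrow X$ contracts no divisor.

Let $g:\widetilde X\to X$ and $g':\widetilde X\to M$ be a common resolution. Let $H$ be ample on $M$, and put $D=g_*g'^*H$. Then $D$ is ample on $A$, so $q(D,\ell)>0$ and $D$ is $f$-ample. After adding to $H$ an ample class from $B$, we may assume that $D$ is ample. The divisor $g^*D-g'^*H$ is $g$-exceptional, hence also $g'$-exceptional. It is $g'$-nef and its opposite is $g$-nef, so it vanishes by the negativity lemma. Thus $g$ and $g'$ contract the same curves.
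\end{proof}

From now on we identify $M$ with $X$.

\subsection{All the limits are stable}

Define endomorphisms of $H^*(X,\Q)$ by
\[
\phi(\gamma)=p_{X*}\bigl(v(\mc F)\cdot u^*\gamma\bigr),\qquad
\phi'(\gamma)=u_*p_{Y*}\bigl(v(\mc F)^\vee\cdot\gamma\bigr).
\]
For a sheaf $G$ on $X$, Riemann--Roch gives $\phi'(v(G))=u_*\ch\RHom(\mc F,G)$, where $\RHom$ is taken relative to $Y$. Let $e=\deg u$ and let $x$ be general. Then $\phi([\mathrm{pt}])=e\,v(F_x)$ and $\phi'(v(F_x))=e\,[\mathrm{pt}]$.

Similarly, $\phi'\phi$ is the correspondence $(u\times u)_*\ch(Q)$, where $Q$ is the complex on $Y\times Y$ with fibers $\RHom(F_y,F_{y'})$. By \eqref{finite} and the sentence following it, the image of the support of $Q$ in $X\times X$ is finite over $X$. Over $X_U$ it is the diagonal. So $\phi'\phi$ is a multiple of the diagonal plus cycles of dimension less than $2n$. The latter raise the cohomological degree, and evaluating on a point shows that the multiple is $e^2$.

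Hence $\phi'\phi$ is invertible. It follows that $\phi'$ is surjective and, being an endomorphism, injective. This is where Lemma \ref{iso} is needed.

Let $G$ be a Jordan--H\"older factor of some $F_y$. By \eqref{finite}, $\phi'(v(G))$ is a multiple of the class of a point. By injectivity $v(G)$ is proportional to $v(F_x)$, so $v(G)=\rho(G)v(F_x)$. Then $\rho(G)=\chi(G)$ is an integer, and $\rho(G)=1$. Thus every $F_y$ is stable.

The gerbe in (M1) is trivial over $X$, because $\det R\Gamma(X,F)$ has weight $\chi(F)=1$. So there is a universal sheaf $\mc K$ on $X\times X$. By Lemma \ref{orth} and (F5) it defines an autoequivalence. It is a sheaf on $X\times_BX$, because it is flat over $X$ and this holds generically. Its fibers are Cohen--Macaulay by Theorem \ref{fibers} a). This proves Theorem \ref{fmthm}. \qed

\section{Two fibrations and a vector bundle}\label{two}

In this section $(X,h)$ is one of the polarized manifolds given by Proposition \ref{special}. It has maximal Picard number, and $h=\ell+\ell'$, where $\ell$ and $\ell'$ define Lagrangian fibrations $f:X\to B$ and $f':X\to B'$. Theorem \ref{fmthm} applies to both fibrations, with a common $r$. Since $h$ is ample, $(f,f'):X\to B\times B'$ is finite. We set
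\[
\varphi(x)=\frac{2q(x,h)}{q(h)}\,h-x .
\]
This is a rational Hodge isometry of $H^2(X)$ which fixes $h$ and exchanges $\ell$ and $\ell'$.

\begin{prop}\label{bundle}
There is a vector bundle $\mc E$ on $X\times X$ with the following properties.

a) It is the kernel of an autoequivalence, which acts on cohomology as $e^{h/r}\exp(c\Lambda_h)e^{-h/r}$ with $c\ne0$.

b) The class $c_1(\mc E)$ lies in $\Q h\oplus\Q h$. The class $c_2(\Shend\,\mc E)$ is killed by $\xi\otimes1+1\otimes\varphi\xi\varphi^{-1}$ for all $\xi\in\mathfrak{so}(H^2)$.

c) For $\omega$ in a non-empty open subset of the K\"ahler cone, $\varphi(\omega)$ is K\"ahler and $\mc E$ is slope-stable for $(\omega,\varphi(\omega))$.
\end{prop}

\subsection{A unipotent autoequivalence}

Let $\Phi$ be the autoequivalence attached to $f$, and let $\Xi=e^{-h/r}\circ\Phi^H$, where $\Phi^H$ is its action on cohomology. The operator $\Xi$ normalizes $\mathfrak g$ and sends the class of a point to a multiple of $\ell^n$. By (F3) it conjugates $\beta\wedge H^2$ onto $\ell\wedge\ell^\perp$. So there is $\theta\in H^2(X,\Q)$ with
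\[
\Xi\,(\beta\wedge\theta)\,\Xi^{-1}=\alpha\wedge\ell .
\]
Both $\Xi$ and $\alpha\wedge\ell$ preserve the grading of $\bigoplus H^{i,j}$ by $i-j$. Hence $\theta\in\NS(X)_\Q$.

We claim that $q(\theta,\ell)\ne0$. The functor $\Phi$ commutes with line bundles from $B$, so $\Xi$ commutes with $\beta\wedge\ell$. Cup product with $\theta^n\ell^n$ is therefore conjugate to $(\alpha\wedge\ell)^n(\beta\wedge\ell)^n$. By Witt's theorem over $\C$, this operator is in turn conjugate to a non-zero multiple of $(\beta\wedge\ell')^n(\beta\wedge\ell)^n$. As $\ell'^n\ell^n\ne0$, the claim follows. Consequently $\theta$ or $-\theta$ is $f$-ample.

For $N>0$ large and divisible, put
\[
\Psi=\Phi\circ(\otimes\,\OO(N\theta))\circ\Phi^{-1},\qquad\text{so that}\qquad
\Psi^H=e^{h/r}\exp(N\alpha\wedge\ell)\,e^{-h/r}.
\]

\begin{lem}\label{cm}
Up to a shift, the kernel of $\Psi$ is a Cohen--Macaulay sheaf $\mc T$ of dimension $3n$ on $X\times_BX$.
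\end{lem}

\begin{proof}
The kernel of $\Psi^{-1}$ is a shift of the transposed dual of the kernel of $\Psi$. So we may assume that $\theta$ is $f$-ample.

The kernel of $\Phi^{-1}$ is a shift of the transpose of $\mc K^*=\Shext^n(\mc K,\OO)$, which is again a flat family of Cohen--Macaulay sheaves. Number the factors of $X^3$ by $0,1,2$. The sheaf $\mc G=p_{01}^*\mc K^*\otimes p_{02}^*\mc K$ is flat over the factor $0$, with fibers $K_x^*\boxtimes K_x$. Hence it is Cohen--Macaulay of codimension $2n$, and it lives on $X\times_BX\times_BX$.

Up to a shift, the kernel of $\Psi$ is $\mc T=Rp_{12*}(\mc G\otimes p_0^*\OO(N\theta))$, which is a sheaf for $N\gg0$. Grothendieck duality gives
\[
\Shext^i(\mc T,\OO)=R^ip_{12*}\bigl(\Shext^{2n}(\mc G,\OO)\otimes p_0^*\OO(-N\theta)\bigr).
\]
This vanishes for $i>n$, because the fibers of $f$ have dimension $n$. It vanishes for $i<n$, because $X\times_BX$ has codimension $n$.
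\end{proof}

On a general fiber $A$, the sheaf $\mc T$ restricts to a vector bundle on $A\times A$. This bundle is the kernel of an autoequivalence composed of Fourier transforms and twists by line bundles. So its restrictions $T_z$ to $\{z\}\times A$ are simple, semihomogeneous and pairwise non-isomorphic. The same holds for its restrictions $T^z$ to $A\times\{z\}$.

\subsection{Proof of Proposition \ref{bundle}}

Construct $\Psi'$ and $\mc T'$ from $f'$, with the same $N$. Up to a shift, the kernel of $\Psi'\circ\Psi$ is
\[
\mc E=Rp_{02*}\bigl(p_{01}^*\mc T\otimes^Lp_{12}^*\mc T'\bigr).
\]
The two factors are Cohen--Macaulay of codimension $n$ in $X^3$. The intersection of their supports is finite over $X\times X$, because $(f,f')$ is finite. So they meet properly, they are Tor-independent, and their tensor product is Cohen--Macaulay of dimension $4n$. Its finite direct image $\mc E$ is therefore a vector bundle.

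a) Since $\alpha\wedge\ell$ and $\alpha\wedge\ell'$ commute, $\Psi'\circ\Psi$ acts as $g=e^{h/r}\exp(N\alpha\wedge h)e^{-h/r}$. So $\Phi_{\mc E}$ acts as $\pm g$. The component of degree zero of $g([\mathrm{pt}])$ is a positive multiple of $\Lambda_h^{2n}h^{2n}$, which is positive. Since $\rk\mc E>0$, the sign is $+$.

b) The operator $g$ comes from the Lefschetz action of $SL_2(\Q)$ attached to $h$, and it lies in the big Bruhat cell. Write $g=e^{t_2h}\,w\,e^{t_1h}$ with $w$ antidiagonal. Then
\[
v(\mc E)=e^{(t_1h,\,t_2h)}\,[w],
\]
where $[w]$ is the class of $w$ as a correspondence and the Mukai vector is taken on $X\times X$.

The operator $w$ reverses degrees, so $[w]\in\bigoplus H^k\otimes H^k$. This class has no component of degree two, which gives the statement on $c_1$. On $H^2\subset\widetilde H$, the element $w$ acts as the reflection in $h$, which is $-\varphi$. So $w\xi w^{-1}=\varphi\xi\varphi^{-1}$ for $\xi\in\mathfrak{so}(H^2)$, and $[w]$ is killed by the derivations in the statement. The same is then true of $\ch(\Shend\,\mc E)=[w][w]^\vee/\td_{X\times X}$.

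c) Let $A\times A'$ be a general fiber of $f\times f'$. Then
\[
\mc E|_{A\times A'}=\bigoplus_{z\in A\cap A'}T^z\boxtimes T'_z .
\]
The summands are simple and semihomogeneous. They have the same Chern classes and are pairwise non-isomorphic. A simple semihomogeneous bundle is the direct image of a line bundle under an isogeny \cite[Theorem 5.8]{Mu78}. It is therefore polystable, and hence slope-stable.

Let $G\subset\mc E$ be a saturated subsheaf of intermediate rank, and write
\[
\frac{c_1(G)}{\rk G}-\frac{c_1(\mc E)}{\rk\mc E}=(x_1,x_2).
\]
The slope of $G$ on $A\times A'$ is at most that of $\mc E$. If equality held, $G$ would restrict to the sum over a proper non-empty subset of $A\cap A'$, invariant under the monodromy of $X\to B\times B'$. This is impossible since $X$ is irreducible.

As $q(h,\ell)=q(h,\ell')$, the strict inequality of slopes for $(h,h)$ reads $q(x_1,\ell)+q(x_2,\ell')<0$. These numbers have bounded denominators, so they are at most some $-\eps_0<0$. For $\omega_0$ in a small neighborhood of $h$, both $\omega_0$ and $\varphi(\omega_0)$ are K\"ahler, and $q(x_1,\omega_0)+q(x_2,\varphi(\omega_0))$ is bounded above by a constant $C_3$ independent of $G$ and $\omega_0$.

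Take $\omega=\omega_0+k\ell$ with $k>0$ and $k\eps_0>C_3$. Then $\omega$ and $\varphi(\omega)=\varphi(\omega_0)+k\ell'$ are K\"ahler classes of the same square, and $q(x_1,\omega)+q(x_2,\varphi(\omega))<0$ for all $G$. By the Fujiki relation, this is slope-stability. \qed

\section{Deforming the kernel}\label{deform}

We now prove Theorem \ref{main}. The twistor argument is Markman's \cite{Ma20,Ma24}, and the remark that it preserves equivalences is due to G. and M. Kapustka \cite{KK}. We use two results on a compact K\"ahler manifold with a hyperk\"ahler metric.

\smallskip
(H1) \cite{AB}, \cite{Ve2}, \cite[Section 6]{Ma20}. A slope-stable holomorphic projective bundle has a Hermite--Einstein connection. If $c_2$ of its endomorphism bundle is $SU(2)$-invariant, then the curvature is $SU(2)$-invariant. The connection then defines a slope-stable holomorphic projective bundle for every complex structure of the twistor line.

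(H2) \cite[Corollary 8.1]{Ve2}. For a vector bundle with a unitary connection of $SU(2)$-invariant curvature, the dimensions of the cohomology groups are constant along the twistor line.

\begin{proof}[Proof of Theorem \ref{main}]
Let $(X_0,h)$ be a small deformation of $(X,h)$ as in Proposition \ref{special}, and mark the two manifolds compatibly. Let $\mc E_0$ be the bundle on $X_0\times X_0$ given by Proposition \ref{bundle}.

Choose a very general class $\omega_0$ in the open set of Proposition \ref{bundle} c). Choose a very general K\"ahler class $\omega_1$ on $X$, so close to $h$ that $\varphi(\omega_1)$ is K\"ahler. The twistor lines of $(X_0,\omega_0)$ and $(X,\omega_1)$ contain manifolds with trivial Picard group. By (F4), they are the first and last lines of a chain from $X_0$ to $X$ whose nodes have trivial Picard group.

We move the first factor of $X_0\times X_0$ along this chain. Whenever it moves along the line of a K\"ahler class $\omega$, we move the second factor along the line of $\varphi(\omega)$, so that $\varphi$ remains a Hodge isometry. This is possible at the start by the choice of $\omega_0$. It is possible at each node because there both K\"ahler cones equal the positive cones, by (F1), and $\varphi$ matches them.

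By Proposition \ref{bundle} b), the class $c_2(\Shend\,\mc E_0)$ is $SU(2)$-invariant along each line. So (H1) carries $\PP(\mc E_0)$ along the first line. At a node the product has trivial N\'eron--Severi group. Hence stability there does not depend on the K\"ahler class, and we can apply (H1) again.

At the end the first factor is $X$. The second factor has the same period as $X$, because $\varphi(\sigma)=-\sigma$, and $\varphi(\omega_1)$ is a K\"ahler class on both. By (F4) it is isomorphic to $X$, compatibly with the markings.

Throughout, we keep the $C^\infty$ bundle $\mc E$ underlying $\mc E_0$. We also keep a unitary connection on its determinant which is a sum of pull-backs from the two factors. Each of our projective connections then lifts uniquely to $\mc E$. For two points $x,y$ of the first factor, the determinant connection cancels in $E_x^\vee\otimes E_y$. So this bundle has $SU(2)$-invariant curvature along each line, and its holomorphic structure does not change when we switch lines at a node. By (H2), the numbers $h^i(E_x^\vee\otimes E_y)$ are constant along the chain.

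On $X\times X$ the class $c_1(\mc E)\in\Q h\oplus\Q h$ has type $(1,1)$. We may therefore replace the determinant connection by one of the same kind with curvature of type $(1,1)$. This makes $\mc E$ a holomorphic, hence algebraic, vector bundle, and does not affect $E_x^\vee\otimes E_y$. The criterion (F5) holds for $\mc E_0$, so it holds for $\mc E$. This proves i). The Chern character of $\mc E$ has not changed, and all our identifications respect the markings. So iii) follows from Proposition \ref{bundle} a).

Each $E_x$ carries a Hermite--Einstein connection for $\varphi(\omega_1)$ and is simple. It is therefore slope-stable for $\varphi(\omega_1)$. Consider the classes
\[
y=\frac{c_1(G)}{\rk G}-\frac{c_1(E_x)}{\rk E_x},\qquad x\in X,\quad G\subset E_x\ \text{ of intermediate rank}.
\]
Stability means that $q(y,\bar\omega)<0$ for all of them, where $\bar\omega$ is the orthogonal projection of $\varphi(\omega_1)$ to $\NS(X)_\R$. The class $\bar\omega$ is close to $h$, hence ample. The classes $y$ lie in a lattice. Since all the $E_x$ embed in one bundle $\OO(mh)^{\oplus k}$, the functions $q(y,\cdot)$ are uniformly bounded above on a neighborhood of $\bar\omega$ in $\NS(X)_\R$. So only finitely many of them take a non-negative value on a smaller neighborhood. It follows that all the $E_x$ are slope-stable for every rational class close enough to $\bar\omega$.

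For such a polarization, $x\mapsto[E_x]$ is an injective morphism from $X$ to the moduli space. By (F5) it is bijective on Zariski tangent spaces. As $X$ is smooth and projective, this morphism is an open and closed immersion. This proves ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
The first statement is contained in Theorem \ref{main}. Consider the action of $\otimes\,\OO(h)$ and $\Phi_{\mc E}$ on the subring generated by $H^2$. After conjugation by $e^{-h/r}$, they act through non-trivial upper and lower unipotent matrices in $PSL_2(\Q)$. High powers of these matrices generate a free group.
\end{proof}

\section{Further remarks}

1) The hypothesis $b_2\ge5$ is used for (F1) and to find isotropic classes. Our method says nothing about hypothetical manifolds with $b_2=3$ or $4$. Nor does the theorem classify hyperk\"ahler manifolds: it gives a modular description of each of them, whatever the list may be.

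2) The equality $\chi(F_x)=1$ is what excludes strictly semistable limits in Section \ref{fm}. For line bundles of degree zero on the fibers such limits do occur, and they account for the singularities studied in \cite{ASF}. Theorem \ref{fibers} covers this case too, with $a=0$, when the ambient manifold is smooth of maximal Picard number.

3) Theorem \ref{main} applies to the smooth projective models of the hyperelliptic relative Prym varieties of \cite{ASF}. It does not apply to the non-hyperelliptic ones, which have no symplectic resolution. Smoothness enters both in the construction of $\mc A$ and in Lemma \ref{orth}, and we do not know which category should replace $D^b(X)$ for those varieties.

\appendix
\section{Manifolds of maximal Picard number}

\begin{prop}\label{special}
Let $(X,h)$ be a polarized hyperk\"ahler manifold with $b_2\ge5$. There are arbitrarily small polarized deformations $(X_0,h)$ of maximal Picard number with the following property. We have $h=\ell+\ell'$, where $\ell,\ell'\in\NS(X_0)_\Q$ are isotropic and define Lagrangian fibrations. Moreover, if $D\in\NS(X_0)$ and $q(D,\ell)>0$, then $D+k\ell$ is ample for $k\gg0$, and likewise for $\ell'$.
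\end{prop}

\begin{proof}
Let $\Omega$ be a small, relatively compact neighborhood of the period of $X$ in the period domain of $h^\perp$, over which $h$ stays ample. We use the following standard finiteness. In a given lattice in $h^\perp$, only finitely many vectors with square bounded below by a given constant are orthogonal to some period in $\Omega$.

By Meyer's theorem $H^2(X,\Q)$ contains an isotropic vector, and so it is spanned by isotropic vectors. Choose one, $u$, with $2q(u,h)=q(h)$. Then $2u-h$ is a rational point of the quadric
\[
\{e\in h^\perp:\ q(e)=-q(h)\},
\]
whose rational points are therefore dense in its real points. The real points $e$ with $e^\perp\cap\Omega\ne\emptyset$ form a non-empty open set.

Only finitely many rational $e$ in this set are such that the plane $\langle h,e\rangle$ contains a short class $\delta$. Indeed, in that case $q(h,\delta)^2-q(h)q(\delta)$ is the square of an integer $m$. The product $(q(h,\delta)-m)(q(h,\delta)+m)$ is a bounded non-zero integer, so $m$ is bounded. The projection of $\delta$ to $h^\perp$ spans $\Q e$, lies in a fixed lattice and has square $-m^2/q(h)$, and the finiteness applies.

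Fix any other rational $e$ in the open set, and put $\ell=(h+e)/2$ and $\ell'=(h-e)/2$. Let $\delta$ be a short class, orthogonal to a period in $e^\perp\cap\Omega$, with $q(\delta,\ell)q(\delta,\ell')\le0$. Its projection to $\langle h,e\rangle$ has non-positive square. So its projection $\delta'$ to $\langle h,e\rangle^\perp$, which is non-zero, has $q(\delta')\ge-C$. There are finitely many such $\delta'$.

The set $e^\perp\cap\Omega$ has dimension $b_2-4\ge1$, and the periods of maximal Picard number are dense in it. Choose one which is orthogonal to no $\delta'$, and let $X_0$ be the corresponding deformation. Then
\[
q(\delta,\ell)\,q(\delta,\ell')>0\qquad\text{for every short }\delta\in\NS(X_0).
\]
By (F1) the classes $\ell$ and $\ell'$ are nef, and by (F2) they define Lagrangian fibrations.

Let $q(D,\ell)>0$, and let $y$ lie on the segment from $h+k\ell$ to $D+k\ell$. Then $q(y,\ell)$ is positive and bounded, while $q(y)\to\infty$ with $k$, uniformly in $y$. Suppose that a short $\delta\in\NS(X_0)$ is orthogonal to $y$. The Cauchy--Schwarz inequality in the negative definite space $y^\perp\subset\NS(X_0)_\R$ gives
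\[
0<q(\delta,\ell)^2\le C\,q(y,\ell)^2/q(y).
\]
This is impossible for large $k$, since $q(\delta,\ell)$ has bounded denominator. By (F1), $D+k\ell$ is ample.
\end{proof}

\begin{prop}\label{exact}
Let $X$ be a projective hyperk\"ahler manifold of maximal Picard number, spread out with $\sigma$ over a smooth $\Z$-algebra $R\subset\C$ of finite type. Then $\operatorname{Spec}R$ has closed points of arbitrarily large characteristic at which \eqref{eta} holds.
\end{prop}

\begin{proof}
We may enlarge $R$. So assume that $\NS(X)$ is defined over $R$, and that the Hodge and de Rham cohomology groups are free and commute with base change. Put $b(x,y)=\int xy\,h^{2n-2}$. We may also assume that $b$ is perfect on $\NS\otimes R$, and that $F^1H^2_{dR}$ is the $b$-orthogonal sum of $R\sigma$ and $\NS\otimes R$.

The orthogonal complement $T$ of $\NS(X)$ in $H^2(X,\Q)$ is a definite plane. Hence $T\otimes\Q_p$ is anisotropic for infinitely many $p$. Take a closed point of such a characteristic, with residue field $\kappa$, and lift it to a point with values in the Witt ring $W(\kappa)$. The second $p$-adic \'etale cohomology of the resulting geometric generic fiber is $\NS\otimes\Q_p(-1)\oplus T_p$. The equivariant pairing $b:T_p\otimes T_p\to\Q_p(-2)$ is anisotropic.

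We claim that Frobenius vanishes on $H^2(X_\kappa,\OO)$. Otherwise the second crystalline cohomology has a non-zero part of slope zero. By the crystalline comparison theorem \cite{Fa}, this part corresponds to an unramified subrepresentation of \'etale cohomology. Inertia acts on $\Q_p(-1)$ by a character of infinite order. So this subrepresentation lies in $T_p$ and is isotropic, a contradiction.

Now let $C_0\subset C_1\subset H^2_{dR}(X_\kappa)$ be the conjugate filtration, so that $C_j$ is the image of $\mathbb H^2(\tau_{\le j}\Omega^\bullet)$. The conjugate spectral sequence degenerates for reasons of dimension, so $C_0$ is a line. By the claim, $C_0\subset F^1$. Divisor classes lie in $C_1$, and $C_0\cdot C_1^{2n-1}=0$ because $\mathbb H^{4n}(\tau_{\le2n-1}\Omega^\bullet)=0$. Thus $C_0$ is orthogonal to $\NS$, and $C_0=\kappa\sigma$.

Consequently $\sigma$ maps to zero in $\mathbb H^2$ of the complex $\tau_{\ge1}\Omega^\bullet=[\Omega^1/d\OO\to\Omega^2\to\cdots]$. This says precisely that $\sigma$ is the differential of a global section of $\Omega^1/d\OO$.
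\end{proof}

\end{document}
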